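\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\disc}{disc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title{\sffamily\bfseries On Malle's conjecture in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count extensions of $\FF_q(x_1, \dots, x_n)$, for $n \geq 2$, by the degree of their discriminant. For every $q$ and every permutation group $G$ of order prime to $q$ that occurs at all, we decide whether the count grows at the rate predicted by Malle's heuristic. It does if and only if one of the elements of $G$ responsible for the prediction is central, and then we prove an asymptotic formula. This includes all nilpotent groups of order prime to $q$ in the regular representation.

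The main new ingredient is a large deviation estimate for the singularities of a hypersurface over a fixed finite field.
\end{abstract}

\section{Introduction}
Fix a finite field $k = \FF_q$ of characteristic $p$ and let $K = k(x_1, \dots, x_n)$ be the function field of $\PP^n$. Let $G \subseteq S_d$ be a non-trivial transitive group of order prime to $p$. A continuous homomorphism $\psi: G_K \to G$ defines an \'etale $K$-algebra of degree $d$, and we write $\disc(\psi)$ for the degree of its discriminant divisor on $\PP^n$. Call $\psi$ \emph{geometric} if it maps $G_{\kb K}$ onto $G$. Our subject is the growth of
\[
N(D, G, K) := \#\{\psi : G_K \to G \text{ geometric} : \disc(\psi) \leq D\}.
\]

For $g \in G$ let $\ind(g)$ be $d$ minus the number of orbits of $g$. When $n = 1$, the weak form of Malle's conjecture \cite{Malle1, Malle2, EV} predicts that $\log_q N(D, G, K) \sim D/\min_{g \neq 1} \ind(g)$. The heuristic behind it, made precise by Bhargava \cite{Bhargava}, is that every locally possible pattern of ramification is realized by about one extension on average.

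This heuristic makes sense in any dimension. Let $f(g)$ be the least $f \geq 1$ such that $g^{q^f}$ is conjugate to $g$. Ramification of type $g$ is locally possible along a prime divisor of $\PP^n$ exactly when the constant field of that divisor contains $\FF_{q^{f(g)}}$. Put
\[
\alpha(g) := \frac{1}{n! \cdot \ind(g)^n \cdot f(g)^{n - 1}}, \qquad \alpha(G, K) := \max_{g \neq 1} \alpha(g),
\]
and call $g$ \emph{dominant} if it attains the maximum. There are $q^{(\alpha(G, K) + o(1)) D^n}$ locally possible patterns of discriminant at most $D$, so the prediction is
\begin{align}
\label{eMalle}
\log_q N(D, G, K) \sim \alpha(G, K) D^n.
\end{align}
For $n = 1$ this is the weak form above. For $n \geq 2$ we determine when it holds.

\begin{theorem}
\label{tMain}
Let $n \geq 2$ and let $G$ be a non-trivial transitive group of order prime to $q$.
\begin{enumerate}
\item[(a)] Suppose that some dominant element of $G$ is central and that there is at least one geometric $\psi: G_K \to G$. Then there is an integer $M \geq 1$ with the following property. For each residue class modulo $M$ there are a rational number $c > 0$ and a polynomial $\Phi \in \Q[D]$ with leading term $\alpha(G, K) D^n$ such that
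\[
N(D, G, K) \sim c \cdot q^{\Phi(D)}
\]
as $D \to \infty$ in that class.
\item[(b)] Suppose that no dominant element of $G$ is central. Then there is $c > 0$ such that
\[
N(D, G, K) \leq q^{(\alpha(G, K) - c) D^n}
\]
for all sufficiently large $D$.
\end{enumerate}
\end{theorem}

There is no solvability assumption on $G$ and no lower bound on $q$. For instance, every group with a central involution, taken in its regular representation, satisfies the group theoretic condition in (a). The existence hypothesis in (a) is the regular inverse Galois problem over $\FF_q$ and is clearly necessary. It is known for solvable groups by Shafarevich's theorem, and for any given $G$ once $q$ is large \cite{Pop}. The proof also shows that, in case (a), all but a vanishing proportion of the $\psi$ are central twists of finitely many fixed homomorphisms.

\begin{corollary}
\label{cNil}
Let $n \geq 2$ and let $G$ be a non-trivial nilpotent group of order prime to $q$, in its regular representation. Then the asymptotic formula of Theorem \ref{tMain}(a) holds.
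\end{corollary}

No counterexample to the weak form of Malle's conjecture is known over number fields, whereas part (b) supplies many in higher dimension. In particular the analogue of Linnik's conjecture, which would give $q^{(1 + o(1))D^n/n!}$ extensions of each degree $d \geq 2$, fails.

\begin{corollary}
\label{cLinnik}
Let $n \geq 2$ and $3 \leq d < p$. Then there is $c > 0$ such that $N(D, G, K) \leq q^{(1 - c)D^n/n!}$ for every transitive $G \subseteq S_d$ and all sufficiently large $D$.
\end{corollary}

Both parts of Theorem \ref{tMain} rest on the fact that very singular hypersurfaces are very rare. The simplest case of this fact reads as follows.

\begin{theorem}
\label{tGenus}
Let $n \geq 2$ and $\eta > 0$. There is $c > 0$ such that the following holds for all large $b$. Among the forms of degree $b$ in $n + 1$ variables over $\FF_q$, those that are absolutely irreducible and whose generic plane section has geometric genus at most $(1 - \eta) \binom{b - 1}{2}$ make up a proportion of at most $q^{-cb^n}$.
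\end{theorem}

We do not determine the true exponent in case (b), and we do not treat groups of order divisible by $p$.

Over global fields, asymptotic formulas are known for abelian groups by Wright \cite{Wright}. Over number fields, Kl\"uners and Malle \cite{KM} proved the weak form for nilpotent groups in the regular representation. Koymans and Pagano \cite{KP} obtained an asymptotic when moreover \emph{all} elements of minimal index are central, and Alberts, Lemke Oliver, Wang and Wood \cite{ALOWW} treated many groups whose elements of minimal index generate an abelian normal subgroup. From these papers we borrow the device of twisting by characters and summing over the remaining data. Over $\FF_q(x)$ there are results for arbitrary groups by Ellenberg, Tran and Westerland \cite{ETW} and by Landesman and Levy \cite{LL}. They rely on the homology of Hurwitz spaces and need $q$ to be large.

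For $n \geq 2$, counting Kummer extensions comes down to counting polynomials, for which see Carlitz \cite{Carlitz} and Poonen \cite{Poonen}. We know of no earlier asymptotic formula for a non-abelian group. That non-abelian covers of the plane have singular branch curves goes back to Zariski \cite{Zariski}. The quantitative version that we need is a variant of a theorem of Nori \cite[Proposition 3.27]{Nori}, and we prove it by the method of Abhyankar \cite{Abhyankar} and Fulton \cite{Fulton}.

Poonen's sieve \cite{Poonen} bounds the probability of a singular point of large degree by a quantity of the shape $q^{-cb}$. This is not enough for us, because our bound for the number of covers with a given branch divisor is itself exponential in $b$. We reach $q^{-cb^n}$ by combining his idea of adding $p$-th powers with the argument behind the Johnson bound of coding theory \cite{Johnson}, applied to vectors of multiplicities at infinitely near points.

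Section \ref{sPrelim} contains preliminaries. In Section \ref{sUpper} we prove the upper bound in \eqref{eMalle} and show that almost all of the ramification typically lies on a single prime divisor. Section \ref{sGeom} shows that this divisor is very singular if its inertia is not central, and Section \ref{sSieve} counts such divisors. The main theorems are deduced in Section \ref{sProofs}.

\section{Preliminaries and setup}
\label{sPrelim}
From now on $n \geq 2$. Implied constants may depend on $n$, $q$ and $G$. We abbreviate $\alpha := \alpha(G, K)$ and
\[
h(b) := \binom{b + n}{n},
\]
which is the dimension of the space of forms of degree $b$ in $X_0, \dots, X_n$. By a \emph{hypersurface} we mean a prime divisor of $\PP^n_{\kb}$, and by its \emph{conjugates} we mean its images under $\mathrm{Gal}(\kb/k)$. A hypersurface with exactly $m$ conjugates is cut out by a form over $\FF_{q^m}$. We write $H_\infty$ for the hyperplane $X_0 = 0$.

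We use Bertini's theorem in the following form \cite[Chapitre I, \S 6]{Jouanolou}. If $V$ is an irreducible variety over $\kb$ and $V \to \PP^n$ has image of dimension $r$, then the preimage of a general, or of the geometric generic, linear subspace of codimension less than $r$ is irreducible.

Fix a compatible system of primitive roots of unity in $\kb$. It singles out a generator of each tame inertia group. For $\psi: G_K \to G$ and a hypersurface $W$, the images of these generators at $W$ form a conjugacy class $C_W = C_W(\psi)$ of $G$. If $\varphi$ is the inverse of the Frobenius automorphism of $\kb/k$, then the Galois equivariance of the tame character gives
\begin{align}
\label{eBranch}
C_{\varphi W} = C_W^q.
\end{align}
A \emph{pattern} is any assignment $W \mapsto C_W$ that satisfies \eqref{eBranch} and is trivial for all but finitely many $W$. Its \emph{discriminant} is $\sum_W \ind(C_W) \deg W$. Since all ramification is tame, $\disc(\psi)$ is the discriminant of the pattern of $\psi$.

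\begin{lemma}
\label{lMult}
At most $(\# G)^{D + 1}$ homomorphisms $G_K \to G$ have a given pattern of discriminant at most $D$.
\end{lemma}

\begin{proof}
Let $U \subseteq \PP^n_k$ be the complement of the ramified hypersurfaces, whose total degree is at most $D$. Let $\psi_1, \dots, \psi_N$ be distinct homomorphisms with the given pattern. By purity of the branch locus they define a homomorphism $\pi_1(U) \to G^N$. By Bertini's theorem, $\pi_1(U_{\kb})$ has the same image as $\pi_1(L \cap U_{\kb})$ for a general line $L$. This image has order prime to $p$, so it is generated by $D$ elements \cite[XIII, Corollaire 2.12]{SGA1}. Hence the image of $\pi_1(U)$ is generated by $D + 1$ elements. It admits $N$ distinct homomorphisms to $G$, and the bound follows.
\end{proof}

\begin{lemma}
\label{lChar}
Let $g \neq 1$ be central in $G$ and put $f = f(g)$. Let $W$ be a hypersurface of degree $b \geq 2$ with exactly $f$ conjugates. Then there is a character $\chi_{g, W}: G_K \to \langle g \rangle$, unramified outside $H_\infty$ and the conjugates of $W$, with
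\[
C_W(\chi_{g, W}) = g, \qquad C_{H_\infty}(\chi_{g, W}) = g^{-b(1 + q + \dots + q^{f - 1})}.
\]
\end{lemma}

\begin{proof}
The order $m$ of $g$ divides $q^f - 1$. Let $F$ be a form over $\FF_{q^f}$ defining $W$. Identify $\mu_m$ with $\langle g \rangle$ by sending the chosen primitive root to $g$. An $m$-th root of $F/X_0^b$ then defines a character of $G_{\FF_{q^f}K}$, and we let $\chi_{g, W}$ be its corestriction to $G_K$. On $G_{\FF_{q^f}K}$ this corestriction is the product of the $f$ conjugate characters, each of which ramifies only at $H_\infty$ and at its own conjugate of $W$. This gives all claims except the value at $H_\infty$. Over $\kb K$ our character is the Kummer character of a rational function, so $\prod_{W'} C_{W'}^{\deg W'} = 1$. Now use \eqref{eBranch}.
\end{proof}

We fix such a character for every pair $(g, W)$. The next lemma is essentially due to Carlitz \cite{Carlitz}.

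\begin{lemma}
\label{lPrimes}
Fix $f \geq 1$ and let $\pi_f(b)$ be the number of hypersurfaces of degree $b$ with exactly $f$ conjugates. Then $\pi_f(b) \sim q^{f h(b)}/(q^f - 1)$ as $b \to \infty$.
\end{lemma}

\begin{proof}
Put $Q = q^f$. We show that only $o(Q^{h(b)})$ forms over $\FF_Q$ fail to define such a hypersurface. For $0 < j < b$, convexity gives
\[
h(j) + h(b - j) \leq h(1) + h(b - 1) \leq h(b) - b + n.
\]
So $O(bQ^{h(b) - b})$ forms are reducible over $\FF_Q$. A form that is irreducible over $\FF_Q$ but not over $\kb$ is a norm from $\FF_{Q^e}$ for some divisor $e \geq 2$ of $b$. There are at most $Q^{e h(b/e)}$ such norms, and $e h(b/e) \leq h(b)/2 + O(b^{n - 1})$. Finally, $O(Q^{h(b)/2})$ forms are proportional to a form over a proper subfield of $\FF_Q$.
\end{proof}

\section{The upper bound}
\label{sUpper}
Put $A := \max_g \ind(g) f(g)$ and $\epsilon := 1/(8A)$. Given $D$ and a pattern of discriminant at most $D$, call a hypersurface $W$ \emph{large} if
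\begin{itemize}
\item the class $C_W$ is dominant;
\item $W$ has exactly $f(C_W)$ conjugates;
\item $\ind(C_W) f(C_W) \deg W \geq (1 - \epsilon) D$.
\end{itemize}
The large hypersurfaces, if there are any, form a single Galois orbit. Each has degree at least $4\epsilon D$, and the other ramified hypersurfaces have total degree at most $\epsilon D$.

\begin{proposition}
\label{pUpper}
For $D \geq 1$ there are at most $q^{\alpha D^n + O(D^{n - 1})}$ patterns of discriminant at most $D$. There is $\theta < 1$ such that at most $q^{\theta \alpha D^n + O(D^{n - 1})}$ of them have no large hypersurface. The same bounds hold for the number of homomorphisms $G_K \to G$ with these patterns.
\end{proposition}

\begin{proof}
Consider a Galois orbit of ramified hypersurfaces. Choose a member $W$, of degree $j$ say, and put $C = C_W$. By \eqref{eBranch} the orbit has length $e f(C)$ for some integer $e \geq 1$. It contributes
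\[
y = \ind(C) \cdot e f(C) \cdot j
\]
to the discriminant. List the triples $(C, e, j)$, one for each orbit, in some order. There are at most $2^D$ possibilities for the list of the numbers $y$, and at most $y \cdot \# G$ triples for each $y$. So there are $q^{O(D)}$ lists.

For a given triple there are at most $q^{e f(C) h(j)}$ choices of $W$, and
\[
e f(C) h(j) = e^{1 - n} \alpha(C) y^n + O(y^{n - 1}).
\]
The numbers $y$ have sum at most $D$, so the error terms add up to $O(D^{n - 1})$. We always have $e^{1 - n} \alpha(C) y^{n - 1} \leq \alpha D^{n - 1}$, and this gives the first bound. If $W$ is not large, then $e \geq 2$, or $\alpha(C) < \alpha$, or $y < (1 - \epsilon)D$. In each case the last inequality improves by a fixed factor $\theta < 1$, which gives the second bound. The final statement follows from Lemma \ref{lMult}, since $n \geq 2$.
\end{proof}

\section{Non-central inertia and singularities}
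\label{sGeom}
Let $\Omega$ be an algebraically closed extension of $\kb$ of infinite transcendence degree. Fix a plane $\Pi \subseteq \PP^n_\Omega$ that is generic over $\kb$. For $n = 2$ this is just $\PP^2_\Omega$.

Let $f \geq 1$. Call a form $F$ of degree $b \geq 2$ over $\FF_{q^f}$ \emph{admissible} if it is absolutely irreducible and its hypersurface has exactly $f$ conjugates. Write $F_0 = F, F_1, \dots, F_{f - 1}$ for the conjugate forms. By Bertini's theorem they cut out distinct integral curves $B_0, \dots, B_{f - 1}$ of degree $b$ on $\Pi$. Let $\widetilde{B}$ be the normalization of $B_0$. For $z \in \widetilde{B}$ let $i_z$ be the multiplicity of $z$ in the pullback of $B_1 + \dots + B_{f - 1}$. We define
\[
\delta(F) := \binom{b - 1}{2} - \mathrm{genus}(\widetilde{B}), \qquad \tau(F) := \sum_{z \in \widetilde{B}} (i_z - 1)^+,
\]
where $t^+ = \max(t, 0)$. Thus $\delta(F)$ measures the singularities of $B_0$, and $\tau(F)$ measures its failure to be transversal to the union of its conjugates.

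\begin{proposition}
\label{pGeom}
Let $\psi: G_K \to G$ be geometric and let $W$ be the hypersurface of an admissible form $F$ of degree $b$. Let $b'$ be the total degree of the hypersurfaces that ramify in $\psi$ and are not conjugate to $W$. If $C_W(\psi)$ is not central, then
\[
b^2 \leq 8 \delta(F) + 2 \tau(F) + 2 b b'.
\]
\end{proposition}

\begin{proof}
Restrict the $G$-cover to $\Pi$. It stays irreducible by Bertini's theorem. It is \'etale outside $B_0 \cup R \cup B'$, where $R = B_1 + \dots + B_{f - 1}$ and $B'$ is a curve of degree $b'$ not containing $B_0$. At a general point of $B_0$ the branch divisor of $\psi$ is smooth and transversal to $\Pi$. So by Abhyankar's lemma \cite[XIII, \S 5]{SGA1} the inertia groups above $B_0$ are generated by the elements of $C_W(\psi)$.

We first blow up until the branch locus has normal crossings along $B_0$. Resolve the singularities of $B_0$ by blowing up points of multiplicities $m_1, \dots, m_l \geq 2$, and identify its strict transform with $\widetilde{B}$. Since $\sum m_j(m_j - 1) = 2\delta(F)$, we have
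\[
\sum m_j \leq 2 \delta(F), \qquad \widetilde{B}^2 = b^2 - \sum m_j^2 \geq b^2 - 4\delta(F).
\]
Let $T$ be the sum of the total transforms of $R$, of $B'$ and of the $l$ exceptional curves. Its local intersection number with $\widetilde{B}$ at $z$ is $t_z = i_z + j_z$, where $j_z \geq 0$ and
\[
\sum_z j_z = bb' + \sum m_j \leq bb' + 2\delta(F).
\]
If $t_z \leq 1$, then $\widetilde{B} \cup T$ has normal crossings at $z$. If $t_z \geq 2$, we blow up $t_z$ times at the point above $z$ of the strict transform of $\widetilde{B}$. This separates $\widetilde{B}$ from the strict transform of $T$ there, and $\widetilde{B}$ then meets only the last exceptional curve, transversally. The number of these extra blow-ups is at most
\[
2 \sum_z (t_z - 1)^+ \leq 2\tau(F) + 2bb' + 4\delta(F).
\]
On the resulting surface $S$ we therefore have $\widetilde{B}^2 \geq b^2 - 8\delta(F) - 2\tau(F) - 2bb'$. It remains to show that $\widetilde{B}^2 > 0$ forces the inertia to be central.

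So assume that $\widetilde{B}^2 > 0$, and let $\rho: Y \to S$ be the normalization of $S$ in the cover. We claim that $\rho^{-1}(\widetilde{B})$ is connected. Otherwise $\rho^\ast \widetilde{B} = E_1 + E_2$ with disjoint non-zero effective Cartier divisors $E_1, E_2$. Then $E_1 \cdot E_2 = 0$ and $E_i^2 = \rho_\ast E_i \cdot \widetilde{B} > 0$, contrary to the Hodge index theorem.

Next take $y \in \rho^{-1}(\widetilde{B})$. Choose coordinates $u, v$ at $\rho(y)$ such that $\widetilde{B}$ is given by $u = 0$ and the branch locus lies in $uv = 0$. By Abhyankar's lemma the completed local ring of $Y$ at $y$ lies between $\Omega[[u, v]]$ and $\Omega[[u^{1/e}, v^{1/e}]]$, where $e = \# G$. The latter ring has a single prime above $(u)$. So only one component of $\rho^{-1}(\widetilde{B})$ passes through $y$.

It follows that $\rho^{-1}(\widetilde{B})$ is irreducible, so its decomposition group is $G$. The tame character embeds the inertia group in $\Omega^\ast$. It is invariant under conjugation by the decomposition group, because that group fixes $\Omega$. Hence the inertia group is central.
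\end{proof}

\section{Counting singular hypersurfaces}
\label{sSieve}
This section is devoted to the following estimate.

\begin{theorem}
\label{tSieve}
Fix $f \geq 1$ and $0 < \eta < 1$. There is $c > 0$ such that, for all large $b$, at most $q^{f h(b) - cb^n}$ admissible forms of degree $b$ over $\FF_{q^f}$ satisfy $\delta(F) + \tau(F) \geq \eta b^2$.
\end{theorem}

\subsection{Curves through a fixed scheme}
For an irreducible $P \in \Omega[s, t]$ and for $u, v \in \Omega[s, t]$ we put
\[
\gamma_P(u, v) := \sum_z \min(\mathrm{ord}_z \, u, \mathrm{ord}_z \, v),
\]
where $z$ runs over the normalization of the affine curve $P = 0$.

\begin{lemma}
\label{lJohnson}
Let $0 < \lambda < 1$. Let $u, v \in \Omega[s, t]$ have degree at most $2b$ and finitely many common zeros. Let $P_1, \dots, P_N$ be distinct irreducible polynomials of degree $b$ such that
\[
\gamma_{P_i}(u, v) \geq \lambda b^2, \qquad \deg(P_i - P_j) \leq \lambda^2 b/8
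\]
for all $i$ and $j$. Then $N \leq 24/\lambda^2$.
\end{lemma}

\begin{proof}
Let $\mathcal{Z}$ be the finite set of base points, proper and infinitely near, of the pencil spanned by $u$ and $v$ on the affine plane. Let $\nu \in \Z_{\geq 1}^{\mathcal{Z}}$ be the vector of base multiplicities. Let $m_i \in \Z_{\geq 0}^{\mathcal{Z}}$ be the vector of multiplicities of the strict transforms of the curve $P_i = 0$.

On the blow-up of $\mathcal{Z}$, the ideal $(u, v)$ cuts out the sum of the total exceptional divisors with coefficients $\nu$. Hence $\langle \nu, m_i \rangle = \gamma_{P_i}(u, v)$. By B\'ezout's theorem this is at most $2b^2$, and in particular the coordinates of $m_i$ have sum at most $2b^2$. The genus formula gives $\sum_Z m_i(Z)(m_i(Z) - 1) \leq b^2$. Therefore $\langle m_i, m_i \rangle \leq 3b^2$.

Noether's formula for intersection numbers, applied to two general members of the pencil, gives $\langle \nu, \nu \rangle \leq 4b^2$. Applied to $P_i$ and $P_j$ with $i \neq j$, it gives
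\[
\langle m_i, m_j \rangle \leq \dim_\Omega \Omega[s, t]/(P_i, P_i - P_j) \leq \lambda^2 b^2/8.
\]
By the Cauchy--Schwarz inequality we conclude that
\[
N^2 \lambda^2 b^4 \leq \Big\langle \nu, \sum_i m_i \Big\rangle^2 \leq 4b^2 \left(3Nb^2 + N^2 \lambda^2 b^2/8\right),
\]
which rearranges to the stated bound.
\end{proof}

\subsection{Common factors}
Let $\mathcal{P}_b$ be the additive group of polynomials of degree at most $b$ in $\FF_{q^f}[x_1, \dots, x_n]$. A subset of $\mathcal{P}_b$, defined for every $b$, is \emph{negligible} if for some $c > 0$ its density is at most $q^{-cb^n}$ for all large $b$. Fix $0 < \lambda < 1$ and put
\[
V := \{w^p : w \in \FF_q[x_1, \dots, x_n], \ \deg w^p < \lambda^2 b/8\}.
\]
This is an additive group with $\log \# V \gg b^n$, and its elements have vanishing partial derivatives. Let $\mu \neq 0$ be a polynomial of degree at most $1$ over $\FF_{q^f}$. Since $n \geq 2$, we have the following principle:
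\begin{align}
\label{eCoset}
\text{a set meeting each coset of } \mu V \text{ in at most } 4^b \text{ elements is negligible.}
\end{align}
For $F \in \mathcal{P}_b$ with conjugates $F_0 = F, F_1, \dots, F_{f - 1}$ and for $1 \leq i < f$, we write
\[
r_i := F_i - F_0, \qquad J_i := \partial_1 F_i \, \partial_2 F_0 - \partial_2 F_i \, \partial_1 F_0.
\]

\begin{lemma}
\label{lGcd}
For $F$ outside a negligible set, each of the pairs
\[
(\partial_1 F, \partial_2 F), \qquad (r_i, J_i) \quad (1 \leq i < f), \qquad (r_i, r_j) \quad (1 \leq i < j < f)
\]
consists of non-zero polynomials whose greatest common divisor has degree less than $\lambda b$.
\end{lemma}

\begin{proof}
Let $\xi \neq 0$ generate $\FF_{q^f}$ over $\FF_q$, with conjugates $\xi_0 = \xi, \dots, \xi_{f - 1}$. Put
\[
u_{ij} := (\xi_j - \xi_0) r_i - (\xi_i - \xi_0) r_j.
\]
For $e \in V$, the following table shows how each polynomial changes when $F$ is replaced by $F + \mu e$.
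\[
\begin{array}{c|c|c}
\text{polynomial} & \mu & \text{change} \\ \hline
\partial_l F \ (l = 1, 2) & x_l & e \\
\partial_1 r_i & \xi x_1 & (\xi_i - \xi_0) e \\
J_i & x_2 & e \, \partial_1 r_i \\
u_{ij} & \xi^2 & (\xi_i - \xi_0)(\xi_j - \xi_0)(\xi_i - \xi_j) e
\end{array}
\]
In the third row $\partial_1 r_i$ is unchanged. Going down the table and using \eqref{eCoset}, we see that all these polynomials are non-zero outside a negligible set.

Now let $u \neq 0$ have degree at most $2b$, let $v$ be any polynomial and let $\kappa$ be a non-zero constant. Then at most $4^b$ elements $e \in V$ satisfy $\deg \gcd(u, v + \kappa e) \geq \lambda b$. Indeed, $u$ has at most $4^b$ divisors up to scalars, and a divisor of degree at least $\lambda b$ divides $v + \kappa e$ for at most one $e \in V$. We combine this observation with \eqref{eCoset} three times.
\begin{itemize}
\item On a coset of $x_2 V$, the polynomial $\partial_1 F$ is constant and $\partial_2 F$ changes by $e$.
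\item On a coset of $\xi V$, the polynomial $J_i$ is constant and $r_i$ changes by $(\xi_i - \xi_0)e$.
\item On a coset of $\xi V$, also $u_{ij}$ is constant, and $\gcd(r_i, r_j) = \gcd(u_{ij}, r_i)$. \qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{tSieve}}
Both $\delta(F)$ and $\tau(F)$ are sums of non-negative local terms. So for each form that we have to count, the points of one of the $n + 1$ standard affine charts contribute at least $\eta b^2/(n + 1)$. By symmetry it suffices to treat the chart $X_0 \neq 0$, and we view $F$ as an element of $\mathcal{P}_b$. Put
\[
\lambda := \frac{\eta}{2(n + 1)f^2}.
\]
In this chart we parametrize $\Pi$ by $(s, t) \mapsto \mathbf{c} + s\mathbf{a} + t\mathbf{a}'$, where the $3n$ coordinates of $\mathbf{a}, \mathbf{a}', \mathbf{c}$ are algebraically independent over $\kb$. Let $\partial_s$ and $\partial_t$ be the derivatives in the directions $\mathbf{a}$ and $\mathbf{a}'$, and put $J(u) := \partial_s u \, \partial_t F - \partial_t u \, \partial_s F$. We write $\gamma_F(u, v)$ for the value of $\gamma$ on the restrictions of $F$, $u$ and $v$ to $\Pi$.

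Let $z \in \widetilde{B}$ lie above the chart and let $c_z$ be the exponent of the conductor at $z$. The differential $\omega = ds/\partial_t F = -dt/\partial_s F$ has a pole of order exactly $c_z$ at $z$. The numbers $c_z$ above a point of $B_0$ add up to twice the contribution of that point to $\delta(F)$. For both facts see \cite[Chapter IV]{Serre}. Since $du = J(u) \omega$ on $\widetilde{B}$, every polynomial $u$ satisfies
\[
\mathrm{ord}_z \, J(u) = c_z + \mathrm{ord}_z \, du.
\]
Taking $u = s$ and $u = t$ gives
\[
c_z \leq \min(\mathrm{ord}_z \, \partial_s F, \mathrm{ord}_z \, \partial_t F).
\]
Put $o_i := \mathrm{ord}_z \, F_i = \mathrm{ord}_z \, r_i$ for $1 \leq i < f$, so that $i_z = \sum_i o_i$. Taking $u = F_i$ gives
\[
(o_i - 1)^+ \leq \min(\mathrm{ord}_z \, r_i, \mathrm{ord}_z \, J(F_i)).
\]
We also have the elementary inequality
\[
(i_z - 1)^+ \leq \sum_i (o_i - 1)^+ + \sum_{i < j} \min(o_i, o_j).
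\]
Summing over $z$, we find that $\gamma_F(u, v) \geq 2\lambda b^2$ for one of the at most $f^2$ pairs
\begin{align}
\label{ePairs}
(u, v) = (\partial_s F, \partial_t F), \quad (r_i, J(F_i)), \quad (r_i, r_j).
\end{align}
These polynomials have degree at most $2b$. The crucial point is that they depend only on the coset $F + V$.

Discard the negligible set of Lemma \ref{lGcd}. Let $\Delta$ be the greatest common divisor of $u$ and $v$ in $\Omega[x_1, \dots, x_n]$, scaled to have one coefficient equal to $1$. We claim that $\deg \Delta < \lambda b$. First, $\Delta$ has coefficients in $\kb$. For the last two types of pair this holds because $\Delta$ divides $r_i$. For the first type it holds because the coefficients are algebraic both over $k(\mathbf{a})$ and over $k(\mathbf{a}')$. Hence $\Delta$ divides every coefficient of $u$ and $v$, viewed as polynomials in $\mathbf{a}$ and $\mathbf{a}'$. So $\Delta$ divides both members of the corresponding pair in Lemma \ref{lGcd}, which proves the claim.

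By B\'ezout's theorem we now have
\[
\gamma_F(u/\Delta, v/\Delta) \geq 2\lambda b^2 - b \deg \Delta \geq \lambda b^2.
\]
The common zero locus of $u/\Delta$ and $v/\Delta$ has dimension at most $n - 2$, and $\mathbf{c}$ is generic over $k(\mathbf{a}, \mathbf{a}')$. So this locus meets the affine part of $\Pi$ in finitely many points. Distinct elements of $F + V$ have distinct restrictions to $\Pi$. Lemma \ref{lJohnson} therefore shows that, for each pair in \eqref{ePairs}, a coset of $V$ contains at most $24/\lambda^2$ of the remaining forms. The theorem follows from \eqref{eCoset}. \qed

\section{Proof of main theorems}
\label{sProofs}
Theorem \ref{tGenus} follows from the case $f = 1$ of Theorem \ref{tSieve}, since $\binom{b - 1}{2} \geq b^2/3$ for large $b$.

\subsection{Proof of Theorem \ref{tMain}(b)}
Part (b) is a special case of the next proposition, because the class of a large hypersurface is dominant.

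\begin{proposition}
\label{pSaving}
There is $c > 0$ such that, for all large $D$, all but at most $q^{(\alpha - c)D^n}$ of the geometric $\psi$ with $\disc(\psi) \leq D$ have a large hypersurface $W$ with $C_W(\psi)$ central.
\end{proposition}

\begin{proof}
By Proposition \ref{pUpper} we only have to count the $\psi$ with a large hypersurface $W$ whose class $C$ is not central. Fix $C$ and $b = \deg W$; there are $O(D)$ choices. Put $f = f(C)$ and $y = \ind(C) f b$, and let $F$ be an admissible form defining $W$.

In the notation of Proposition \ref{pGeom} we have $b' \leq \epsilon D \leq b/4$. That proposition gives $\delta(F) + \tau(F) \geq b^2/16$. By Theorem \ref{tSieve} there are at most $q^{\alpha y^n - c_1 b^n + O(D^{n - 1})}$ possibilities for $W$, for some $c_1 > 0$. The rest of the pattern has discriminant at most $D - y$. So by Proposition \ref{pUpper} and Lemma \ref{lMult}, each $W$ belongs to at most $q^{\alpha (D - y)^n + O(D^{n - 1})}$ homomorphisms. It remains to note that $y^n + (D - y)^n \leq D^n$ and $b \geq 4\epsilon D$.
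\end{proof}

\subsection{Proof of Theorem \ref{tMain}(a)}
Let $\mathcal{R}$ be a set of representatives for the orbits of $g \mapsto g^q$ on the central dominant elements. It is non-empty by hypothesis. For $g \in \mathcal{R}$ write $A_g := \ind(g) f(g)$. Let $\Psi_g$ be the set of homomorphisms $\psi_0: G_K \to G$ with
\[
\langle g \rangle \cdot \psi_0(G_{\kb K}) = G.
\]
It contains every geometric homomorphism, so it is non-empty as well.

For $\psi_0 \in \Psi_g$ and an integer $b$, modify the pattern of $\psi_0$ by multiplying its class at $H_\infty$ by $g^{-b(1 + q + \dots + q^{f(g) - 1})}$. Let $e(\psi_0, g, b)$ be the discriminant of the result. It depends on $b$ only modulo $\# G$, and it differs from $\disc(\psi_0)$ by at most $d$.

Let $N^\ast(D)$ count the geometric $\psi$ with $\disc(\psi) \leq D$ that have a large hypersurface with central class. We claim that for large $D$
\begin{align}
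\label{eSum}
N^\ast(D) = \sum_{g \in \mathcal{R}} \ \sum_{\substack{0 \leq j \leq \epsilon D \\ j \equiv D \bmod A_g}} \pi_{f(g)}\left(\frac{D - j}{A_g}\right) \cdot \#\left\{\psi_0 \in \Psi_g : e\left(\psi_0, g, \frac{D - j}{A_g}\right) \leq j\right\}.
\end{align}
Indeed, a homomorphism $\psi$ counted on the left has a unique large hypersurface $W$ whose class $g$ lies in $\mathcal{R}$. Put $b = \deg W$ and $j = D - A_g b$. Since $g$ is central, $\psi_0 := \psi \cdot \chi_{g, W}^{-1}$ is a homomorphism. It lies in $\Psi_g$ and is unramified at the conjugates of $W$. Lemma \ref{lChar} gives
\begin{align}
\label{eTwist}
\disc(\psi_0 \cdot \chi_{g, W}) = A_g b + e(\psi_0, g, b),
\end{align}
so $e(\psi_0, g, b) \leq j$.

Conversely, take $g$, $j$, $W$ and $\psi_0$ as on the right of \eqref{eSum}. The branch divisor of $\psi_0$ has degree at most $\epsilon D + 1 < \deg W$. So $\psi_0$ is unramified at the conjugates of $W$, equation \eqref{eTwist} holds, and $W$ is large for $\psi := \psi_0 \cdot \chi_{g, W}$ with class $g$. In particular $\psi(G_{\kb K})$ contains $g$, and therefore equals $\langle g \rangle \cdot \psi_0(G_{\kb K}) = G$. This proves \eqref{eSum}.

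Fix $g \in \mathcal{R}$ and $\psi_0 \in \Psi_g$. For every large $D$ this pair contributes to \eqref{eSum} for some $j = O(1)$. So Lemma \ref{lPrimes} gives a constant $C_1$ with
\begin{align}
\label{eLower}
N^\ast(D) \geq q^{\alpha D^n - C_1 D^{n - 1}}.
\end{align}
By Proposition \ref{pSaving} it follows that $N(D, G, K) \sim N^\ast(D)$.

We next truncate the sum over $j$. For $0 \leq j \leq \epsilon D$ we have
\[
(D - j)^n + j^n \leq (D - j)D^{n - 1} + j (\epsilon D)^{n - 1} \leq D^n - \tfrac{1}{2} j D^{n - 1}.
\]
By Proposition \ref{pUpper} the term with index $j$ in \eqref{eSum} is therefore at most
\[
q^{\alpha D^n - (\alpha j/2 - C_2) D^{n - 1}},
\]
with $C_2$ independent of $j$ and $D$. Comparing with \eqref{eLower}, we find a constant $j_0$ such that the terms with $j > j_0$ contribute $o(N^\ast(D))$.

Only finitely many triples $(g, j, \psi_0)$ can occur with $j \leq j_0$, because then $\disc(\psi_0) \leq j_0 + d$. Whether such a triple occurs depends only on $D$ modulo
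\[
M := \# G \cdot \prod_{g \in \mathcal{R}} A_g.
\]
Fix a residue class modulo $M$. By Lemma \ref{lPrimes} we obtain on this class
\[
N(D, G, K) \sim \sum_{(g, j, \psi_0)} \frac{q^{f(g) h((D - j)/A_g)}}{q^{f(g)} - 1},
\]
where the sum is over a fixed, finite and non-empty set. Each exponent is a polynomial in $D$ with leading term $\alpha D^n$, and it takes integer values on the class. Let $\Phi$ be the eventually largest of these polynomials. Each of the others either differs from $\Phi$ by an integer constant or gives a term that is $o(q^{\Phi(D)})$. This completes the proof. \qed

\subsection{Proof of the corollaries}
\begin{proof}[Proof of Corollary \ref{cNil}]
Let $g$ be dominant and let $g'$ be a power of $g$ of prime order $\ell$. Then $\ind(g') \leq \ind(g)$ and $f(g')$ divides $f(g)$, so $g'$ is dominant too. As $G$ is nilpotent, the normalizer of $\langle g' \rangle$ acts on $\langle g' \rangle$ through an $\ell$-group, hence trivially. So $f(g')$ is the order of $q$ modulo $\ell$. The centre of $G$ contains an element of order $\ell$. It has the same values of $\ind$ and $f$ as $g'$, and so it is dominant.

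It remains to find one geometric homomorphism. Let $m$ exceed the number of prime divisors of $\# G$. By Shafarevich's theorem for global fields \cite[Theorem 9.6.1]{NSW}, applied to $G^m$, the field $k(x_1)$ has $m$ linearly disjoint $G$-extensions. For each prime $\ell$ dividing $\# G$, at most one of them contains $\FF_{q^\ell}$. So one of them has constant field $k$, and its compositum with $K$ is geometric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cLinnik}]
If $\alpha(G, K) < 1/n!$, we apply Proposition \ref{pUpper}. Otherwise the dominant elements are transpositions. The support of a central transposition would be stable under $G$, which is impossible for a transitive group of degree at least $3$. So Theorem \ref{tMain}(b) applies.
\end{proof}

\end{document}
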